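\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ii}{\mathrm i}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\st}{\xrightarrow{\ \mathrm{st}\ }}

\title{Fluctuations of the level crossings of fractional Brownian motion
and of its $1/H$-variation along the Lebesgue partitions}
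\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the limit laws of the level-crossing counts of fractional
Brownian motion for every Hurst index $H\in(0,1)$. After subtraction of
the local time and finitely many of its spatial derivatives, the
rescaled number of crossings of a strip of width $\varepsilon$ converges
stably to a Brownian motion run at the local time. For $H>1/3$ no
derivative is needed and the error has exact order
$\varepsilon^{(1-H)/(2H)}$. This extends Kasahara's theorem for Brownian
motion. The $1/H$-variation along uniform Lebesgue partitions and the
truncated variation have Brownian fluctuations when $H\le3/4$ and
Rosenblatt fluctuations when $H>3/4$. All these limits are
nondegenerate. The strip theorem is a case of a limit theorem for
measurable path functionals, which also extends Jacod's central limit
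theorem for discrete approximations of local time to fractional Brownian
motion. The main tool is a Gaussian decoupling inequality with an
oscillating factor, applied when the starting point is distributed
according to Lebesgue measure.
\end{abstract}

\section{Introduction and statement}
On a fine spatial grid, the crossing counts of fractional Brownian
motion obey laws of large numbers governed by one constant $c_H$. This
paper determines the size and the distribution of the errors in these
laws. Let $B$ be standard fractional Brownian motion (fBm), so that
\[
 B_0=0,\qquad \E(B_t-B_s)^2=|t-s|^{2H},\qquad 0<H<1.
\]
A \emph{crossing} of the strip $[a,a+\varepsilon]$ by a continuous path
$f$ is an interval $[r,r']$ with $\{f(r),f(r')\}=\{a,a+\varepsilon\}$ and
$a<f<a+\varepsilon$ on $(r,r')$. Let $N^\varepsilon(f,a,I)$ be the number
of crossings contained in a compact interval $I$. By
\cite{Loch17}, Theorem~1, its integral over the level is the truncated
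variation:
\begin{equation}\label{eq:indicatrix}
 \int_\R N^\varepsilon(f,a,I)\,da=\TV^\varepsilon(f,I):=
 \sup_{t_0<\dots<t_k\text{ in }I}\
 \sum_{i=1}^k(|f(t_i)-f(t_{i-1})|-\varepsilon)_+ .
\end{equation}
The crossing constant is $c_H=\lim_{m\to\infty}m^{-1}\E\TV^1(B,[0,m])$,
which is positive and finite \cite{DLMP,BL25}. We study
\begin{gather*}
 N^\varepsilon_t(a)=N^\varepsilon(B,a,[0,t]),\\
 V_t^\varepsilon(\rho)=\varepsilon^{1/H}\sum_{k\in\Z}
 N^\varepsilon_t(\rho+k\varepsilon),\qquad
 \overline V{}^\varepsilon_t=\varepsilon^{1/H-1}\TV^\varepsilon(B,[0,t]).
\end{gather*}
Up to two end terms of size at most $\varepsilon^{1/H}$, the quantity
$V^\varepsilon_t(\rho)$ is the $1/H$-variation of $B$ along the Lebesgue
partition generated by the grid $\rho+\varepsilon\Z$. Throughout, set
\[
 n=\varepsilon^{-1/H}\in[2,\infty),\qquad
 q=\min\{j\in\mathbb N:(2j+1)H\ge1\}.
\]
The local time $L_t(a)$ of $B$ has jointly continuous derivatives
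$\partial_a^jL_t(a)$ for $0\le j<q$; see \cite{GH}, Section~28, and also
\cite{JNP}. We write $\beta$ for a standard Brownian motion and $Z$ for a
standard normal variable, both independent of $B$. The symbol $\st$
denotes stable convergence of processes in $D[0,\infty)$ as
$n\to\infty$. For functionals of $B$, it is equivalent to convergence in
law jointly with $B$.

\begin{theorem}[One strip]\label{thm:strip}
Let $0<H<1$. There are real constants $b_0,\dots,b_q$ and $\sigma>0$,
depending only on $H$, with $b_0=c_H$ and $b_1=c_H/2$, such that for
every $a\in\R$,
\begin{equation}\label{eq:strip}
 \boxed{\frac{n^{(1-H)/2}}{\lambda_n}
 \Bigl\{n^{H-1}N_t^\varepsilon(a)
 -\sum_{0\le j<q}b_j\varepsilon^j\partial_a^jL_t(a)\Bigr\}
 \st\sigma\beta_{L_t(a)}.}
\end{equation}
If $(2q+1)H=1$ and $b_q\ne0$, then $\lambda_n=\sqrt{\log n}$ and
$\sigma^2=\sqrt{2/\pi}\,(2q-1)!!\,b_q^2$. In all other cases
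$\lambda_n=1$.
\end{theorem}

Thus the error $\varepsilon^{1/H-1}N_t^\varepsilon(a)-c_HL_t(a)$ is
asymptotically mixed normal of order $\varepsilon^{(1-H)/(2H)}$ when
$H>1/3$, and of order $\varepsilon\sqrt{\log(1/\varepsilon)}$ when
$H=1/3$. When $H<1/3$, the error divided by $\varepsilon$ converges in
probability to $\frac12c_H\partial_aL_t(a)$.

For $H>3/4$, let $R$ be the Rosenblatt process defined on the same space
as $B$ by the $L^2$ limit
\begin{equation}\label{eq:rosenblatt}
 R_t=\lim_{n\to\infty}R^n_t,\qquad
 R^n_t=n^{1-2H}\sum_{1\le k\le nt}\{n^{2H}(B_{k/n}-B_{(k-1)/n})^2-1\}.
\end{equation}

\begin{theorem}[The whole grid]\label{thm:grid}
Let $V^\varepsilon$ be either $V^\varepsilon(\rho)$, with $\rho\in\R$, or
$\overline V{}^\varepsilon$. There are constants $\sigma'>0$ and
$\kappa_H>0$ such that
\[
 \boxed{\begin{aligned}
 \sqrt n\,(V_t^\varepsilon-c_Ht)&\st\sigma'\beta_t
   &&(0<H<3/4),\\
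 \sqrt{n/\log n}\,(V_t^\varepsilon-c_Ht)&\st\tfrac34\kappa_H\beta_t
   &&(H=3/4),\\
 n^{2-2H}(V_t^\varepsilon-c_Ht)&\longrightarrow\kappa_HR_t
   &&(3/4<H<1).
 \end{aligned}}
\]
The last convergence is in probability, locally uniformly in $t$. The
constant $\sigma'$ depends only on $H$ and on which of the two variations
is taken. For both, $\kappa_H=c''(0)/2$, where $c(z)$ is the crossing
constant of the process $B_t+zt$.
\end{theorem}

In particular, for $H>3/4$ each strip has conditionally Gaussian
fluctuations although the sum over the grid does not.
Theorem~\ref{thm:strip} is a case of Theorem~\ref{thm:general}, which
treats measurable path functionals under a weighted $L^2$ condition.
Another case concerns equidistant observations.

\begin{corollary}[Equidistant observations]\label{cor:discrete}
Let $f:\R^2\to\R$ be a Borel function with
$\int_\R\E[(1+|y+Z|)^{2q+4}f(y,Z)^2]\,dy<\infty$. Then
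\eqref{eq:strip} holds, with some $\sigma\ge0$ and the same rule for
$\lambda_n$, when $N_t^\varepsilon(a)$ is replaced by
\[
 \sum_{1\le k<\lfloor nt\rfloor}
 f\bigl(n^H(B_{k/n}-a),\,n^H(B_{(k+1)/n}-B_{k/n})\bigr)
\]
and the coefficients are defined by
\begin{equation}\label{eq:discrete-symbol}
 e^{u^2/8}\int_\R\E\bigl[f(y,Z)e^{\ii u(y+Z/2)}\bigr]dy
 =\sum_{j\le q}b_j(\ii u)^j+o(|u|^q),\qquad u\to0.
\end{equation}
For the number of sign changes, $f(y,z)=\mathbf1_{\{y(y+z)<0\}}$, the
coefficients begin with $b_0=\sqrt{2/\pi}$, $b_1=0$, $b_2=-b_0/24$. In
this case \eqref{eq:strip} contains neither derivatives nor a logarithm
exactly when $H>1/5$, and then $\sigma>0$.
\end{corollary}

\subsection{Background and earlier results}
For Brownian motion, the convergence of normalized crossing counts to
local time is L\'evy's downcrossing theorem, and its second-order form
is due to Kasahara \cite{Kasahara}. \L ochowski and Ghomrasni \cite{LG}
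extended it to diffusions. \L ochowski and Mi\l o\'s \cite{LM} proved the
central limit theorem for the truncated variation of diffusions. These
arguments use the Markov or the semimartingale property.

For fBm, Das, \L ochowski, Matsuda and Perkowski \cite{DLMP} proved that
$V_t^\varepsilon(\rho)\to c_Ht$ for all $H$, and that the normalized
strip counts converge to local time for $H<1/2$. Bednorz and \L ochowski
\cite{BL25} obtained weak convergence in the level variable for all $H$.
Their concentration inequalities bound the fluctuations of
$\overline V{}^\varepsilon$ by $n^{-1/2}$ for $H\le1/2$ and by $n^{H-1}$
for $H>1/2$. Theorem~\ref{thm:grid} shows that the first order is exact
and the second is not. In \cite{BL26} the same authors determined the
sign of $c_H-\E|Z|^{1/H}$ by a Gaussian comparison for truncated
variation. That comparison is what gives $\kappa_H>0$ below. We know of
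no earlier limit law for the fluctuations of $N^\varepsilon$,
$V^\varepsilon$ or $\overline V{}^\varepsilon$ at any $H\ne1/2$.

The closest second-order results for fBm concern the integrals
$\int_0^tf(n^H(B_s-a))\,ds$, whose integrand depends only on the current
position. Mixed normal limits were found by Hu, Nualart and Xu
\cite{HNX,NX}. Jaramillo, Nourdin, Nualart and Peccati \cite{JNNP}
described the transition at $H=1/3$, and Hong, Liu and Xu \cite{HLX} the
next one at $H=1/5$. Discrete sums of this kind are studied in
\cite{Jeg,JNP}. For the statistics of Corollary~\ref{cor:discrete},
Jacod \cite{Jacod98} proved the central limit theorem for diffusions, and
Podolskij and Rosenbaum \cite{PR} the law of large numbers for fBm; see
also \cite{MP}.

\subsection{The decoupling mechanism and the plan of the proof}
A crossing count depends discontinuously on a whole piece of the path,
so the explicit moment formulas available for $\int f(B_s)\,ds$ are lost.
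We use only $L^2$ estimates. If the starting point is distributed
according to Lebesgue measure, fBm becomes stationary under an infinite
measure. A Fourier transform in the starting point reduces conditioning
on the remote past to expressions $\E[Ge^{\ii u\Delta}\mid\text{past}]$.
Here $G$ depends on the increments in a short window, and $\Delta$ is the
displacement from the past to that window.

The displacement is measured to a particular linear functional of the
window, which we call its centre. With this choice, $\Delta$ is almost
uncorrelated with the increments inside the window. All slowly decaying
dependence is then recorded by finitely many Taylor coefficients of one
function of $u$, and derivatives of local time cancel these coefficients.
What remains can be approximated by a martingale by the method of Gordin
and Hannan \cite{Gordin,Hannan}. The estimate with $u\in\R$ treats one
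strip, and the same estimate with $u\in2\pi\Z$ treats the grid.
Asymptotic independence of distant fBm increments was used for related
laws of large numbers in \cite{Picard,MP,DLMP}.

Section~\ref{sec:decoupling} proves the decoupling inequality, and
Section~\ref{sec:martingale} the martingale approximation.
Sections~\ref{sec:level} and~\ref{sec:grid} establish the two limit
theorems. Section~\ref{sec:positive} shows that their constants are
strictly positive. The letters $c,C$ without an argument denote positive
constants that may change from line to line.

\section{Gaussian decoupling}\label{sec:decoupling}
\subsection{Two stationary models}
Let $W$ be the canonical two-sided Brownian motion under $\PP$, and
realize $B$ as
\[
 B_t=k_H\int_\R\{(t-r)_+^{H-1/2}-(-r)_+^{H-1/2}\}\,dW_r,\qquad t\in\R,
\]
with a normalizing constant $k_H>0$. The two-sided processes $B$ and $W$
generate the same $\sigma$-field up to null sets \cite{PT}. On pairs
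$(x,W)$ define
\[
 X_t=x+B_t,\qquad \PP_x=\delta_x\otimes\PP,\qquad
 \mu=\int_\R\PP_x\,dx,\qquad \nu=\int_0^1\PP_x\,dx.
\]
Under $\nu$ we read $x$ modulo one, so only functionals of period one in
$x$ are allowed. The letter $\mm$ stands for $\mu$ or $\nu$. We write
$\mm(G)$ and $\PP_x(G)$ for integrals, $\|G\|$ and $\|G\|_1$ for the
norms of $L^2(\mm)$ and $L^1(\mm)$, and $|G|_2$ for the norm of
$L^2(\PP)$.

The maps $\theta_t(x,W)=(X_t,W_{t+\cdot}-W_t)$ and
$\Sigma_n(x,W)=(n^Hx,\sqrt n\,W_{\cdot/n})$, the latter defined for all
$n>0$, satisfy
\begin{equation}\label{eq:symmetries}
\begin{aligned}
 X_s\circ\theta_t&=X_{s+t},&\qquad \mm(G\circ\theta_t)&=\mm(G),\\
 X_s\circ\Sigma_n&=n^HX_{s/n},& \mu(G\circ\Sigma_n)&=n^{-H}\mu(G).
\end{aligned}
\end{equation}
Indeed, by Fubini's theorem the pair $(X_t,W)$ has the same distribution
as $(X_0,W)$ under $\mm$. Let $\E_t$ be conditional expectation under
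$\mm$ given $\cF_t=\sigma(X_t,\,W_t-W_s:s\le t)$. These $\sigma$-fields
increase, and $\mm$ is $\sigma$-finite on each of them.

For $j<q$ put $L_t^{(j)}=\partial_a^jL_t(-x)$ and $L_t=L_t^{(0)}$. These
are the local time of $X$ at level zero and its spatial derivatives.
They satisfy $\mu(L_t)=t$ and
\begin{equation}\label{eq:local-scaling}
 L^{(j)}_{nt}\circ\Sigma_n=n^{1-H-jH}L^{(j)}_t .
\end{equation}

\subsection{Cameron--Martin directions}
Let $h\in C^2(\R)$ vanish on a half-line $(-\infty,r_0]$, and let $h'$
have compact support. With
$C_0^{-1}=k_H\int_0^1(1-s)^{H-1/2}s^{1/2-H}ds$, put
\[
 g_h(r)=C_0\int_{-\infty}^r(r-s)^{1/2-H}h''(s)\,ds,\qquad
 \xi_h=\int_\R g_h\,dW.
\]
The function $g_h$ is bounded and vanishes on $(-\infty,r_0]$.
Integration by parts shows that it is $O(r^{-H-1/2})$ at infinity, and
$O(r^{-H-3/2})$ if $h$ has compact support. Fubini's theorem gives
$k_H\int_{-\infty}^t(t-r)^{H-1/2}g_h(r)\,dr=h(t)$. Hence
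\begin{equation}\label{eq:CM}
 \E[\xi_h(B_t-B_s)]=h(t)-h(s),\qquad
 |\xi_{h(\cdot/m)}|_2=m^{-H}|\xi_h|_2 .
\end{equation}
If $h(0)=0$, adding $h$ to $B$ is therefore a Cameron--Martin shift with
density $\exp(\xi_h-|\xi_h|_2^2/2)$. In particular, $B$ has full support
among continuous paths on $[0,1]$ that start at zero.

The next lemma allows us to return from the stationary models to a fixed
starting point.

\begin{lemma}\label{lem:density}
Let $G\ge0$ be a functional of $(X_t)_{t\ge m}$, where $m>0$. Then
$\PP_x(G)\le Cm^{-H}\mu(G)$ for all $x$. If $G$ is periodic and $m\ge1$,
then $|\PP_x(G)-\nu(G)|\le Ce^{-cm^{2H}}\nu(G)$.
\end{lemma}
\begin{proof}
Choose $h$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The
variable $\xi_{h(\cdot/m)}$ is orthogonal to the increments of $B$ after
time $m$, and its covariance with $B_m$ is one. Given these increments,
$X_m$ is thus Gaussian under $\PP_x$ with variance at least $cm^{2H}$.
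Its density is at most $Cm^{-H}$, and for $m\ge1$ its density modulo one
is $1+O(e^{-cm^{2H}})$. Under $\mm$ its conditional distribution is
Lebesgue measure.
\end{proof}

\subsection{The centre of a window and the decoupling inequality}
Let $\cH$ be the closed linear span of $(B_t)_{-1\le t\le0}$, and let
$\Pi$ be the orthogonal projection onto $\cH$. Suppose that $Y$ is a
Wiener integral and that $y(t)=\E[YB_t]$ is $C^2$ on $[-1,0]$. Extend $y$
to a function $h$ supported in $[-2,1]$ with comparable $C^2$ norm. Then
$\Pi Y=\Pi\xi_h$ by \eqref{eq:CM}, so
\begin{equation}\label{eq:projection}
 |\Pi Y|_2\le C\max_{[-1,0]}(|y'|+|y''|).
\end{equation}
There are $\eta,\zeta\in\cH$ such that
\[
 \E[\eta B_t]=t,\qquad \E[\zeta B_t]=\tfrac12|t|^{2H}
 \qquad(-1\le t\le0).
\]
For $\eta$ this follows from \eqref{eq:CM}. For $\zeta$, use in addition
that $\E[B_1B_t]-\frac12|t|^{2H}$ is smooth on $[-1,0]$. We call
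$\bar X=X_0+\zeta$ the \emph{centre} of the window $[-1,0]$. It is at the
same distance from every point of the window:
\begin{equation}\label{eq:centre}
 \Var(X_t-\bar X)=w:=\E\zeta^2\qquad(-1\le t\le0).
\end{equation}

For real $m\ge2$, let $\cP_m$ be the closed span of the increments of $W$
before time $-m$. If $Y\in\cP_m$, differentiation of the kernel of $B$
and the Cauchy--Schwarz inequality give $|y^{(k)}|\le Cm^{H-k}|Y|_2$ on
$[-1,0]$ for $k=1,2$. By \eqref{eq:projection},
\begin{equation}\label{eq:angle}
 |\Pi Y|_2\le Cm^{H-1}|Y|_2,\qquad
 |\Pi Y-y'(0)\eta|_2\le Cm^{H-2}|Y|_2 .
\end{equation}
Let $T:\cH\to\cP_m$ be the orthogonal projection. It is the adjoint of
$\Pi|_{\cP_m}$, so its norm is at most $Cm^{H-1}$. Conditioning on
$\cP_m$ acts as $T^{\otimes k}$ on the $k$th Wiener chaos over $\cH$; see
\cite{Janson}, Chapter~4. This gives Gebelein's inequality
\begin{equation}\label{eq:gebelein}
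 |\E[G\mid\cP_m]-\E G|_2\le Cm^{H-1}|G|_2,\qquad G\in L^2(\sigma(\cH)).
\end{equation}

\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $m\ge2$ and $\Delta=\bar X-X_{-m}$. For every complex
$G\in L^2(\sigma(\cH))$ and every $u\in\R$,
\[
 \bigl|\E[Ge^{\ii u\Delta}\mid\cP_m]\bigr|_2
 \le Ce^{-cu^2m^{2H}}\bigl(|\E G|+m^{H-1}|G|_2\bigr).
\]
\end{lemma}
\begin{proof}
Let $Y_0$ be the component of $\Delta=\zeta-B_{-m}$ orthogonal to
$\cP_m+\cH$. Take $h$ equal to $0$ on $(-\infty,-1]$ and to $1$ on
$[-1/2,\infty)$. Then $\xi_{h(\cdot/m)}$ is orthogonal to $\cP_m+\cH$ and
has covariance one with $\Delta$. Hence $|Y_0|_2\ge cm^H$. Integrating
out $Y_0$ bounds the left side by $e^{-u^2|Y_0|_2^2/2}|G|_2$, which
suffices when $m$ is bounded.

For large $m$ the norm of $T$ is at most $1/2$. Then $\cP_m+\cH$ is
closed, and
\[
 \Delta=Y_0+Y_1+Y_2,\qquad Y_1\in\cP_m,\quad Y_2\in\cH,\quad
 |Y_1|_2\le2|\Delta|_2\le Cm^H.
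\]
The choice of $\zeta$ cancels the singular part of the covariance of
$B_{-m}$ with the window:
\[
 \E[\Delta B_t]=\tfrac12\{(m+t)^{2H}-m^{2H}\}\qquad(-1\le t\le0).
\]
Since $Y_2=\Pi\Delta-\Pi Y_1$, the bounds \eqref{eq:projection} and
\eqref{eq:angle} give $|Y_2|_2\le Cm^{2H-1}$. Now
\[
 \E[Ge^{\ii u\Delta}\mid\cP_m]
 =e^{-u^2|Y_0|_2^2/2}\,e^{\ii uY_1}\,\E[Ge^{\ii uY_2}\mid\cP_m].
\]
By \eqref{eq:gebelein} and $|e^{\ii uY_2}-1|\le|uY_2|$, the last factor
has norm at most $|\E G|+C(1+|u|m^H)m^{H-1}|G|_2$. The Gaussian factor
absorbs $1+|u|m^H$.
\end{proof}

\subsection{Local functionals and their symbols}
For an integer $\ell\ge1$, call $F$ \emph{$\ell$-local} if it is a Borel
function of $(X_t)_{-\ell\le t\le0}$. The centre of this window is
$\bar X_\ell=\ell^H\bar X\circ\Sigma_{1/\ell}$. By scaling,
Lemma~\ref{lem:decoupling} holds for this window when $m\ge2\ell$, with
$(\ell/m)^{1-H}$ in place of $m^{H-1}$.

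We first work under $\mu$. Put $\|F\|_*=\|(1+|X_0|)^{q+2}F\|$. For an
$\ell$-local $F$ with $\|F\|_*<\infty$, the Cauchy--Schwarz inequality
gives
\begin{equation}\label{eq:weighted}
 \Bigl|\int_\R|F|\,dx\Bigr|_2\le C\|F\|_*,\qquad
 \mu(|F||\bar X_\ell|^k)\le C\ell^{kH}\|F\|_*\quad(0\le k\le q+1).
\end{equation}
Define the \emph{symbol} of $F$ on this window, and its coefficients, by
\[
 \widehat F(u)=e^{w\ell^{2H}u^2/2}\mu\bigl(Fe^{\ii u\bar X_\ell}\bigr),
 \qquad b_j(F)=\frac{\widehat F^{(j)}(0)}{\ii^jj!}\quad(0\le j\le q).
\]
The minimality of $q$ gives $qH<1$, so $|b_j(F)|\le C\ell\|F\|_*$.

\begin{lemma}\label{lem:decay}
Let $F$ be $\ell$-local, with $\|F\|_*<\infty$. Let $1\le k\le q+1$, and
suppose that $b_j(F)=0$ for all $j<k$. Then for all $m\ge1$,
\[
 \|\E_{-m}F\|\le C(\ell/m)^\alpha\|F\|_*,\qquad
 \alpha=\min\{(k+\tfrac12)H,\ 1-\tfrac H2\}.
\]
\end{lemma}
\begin{proof}
The claim is trivial for $m<2\ell$. Otherwise write
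$F=f(\bar X_\ell,\omega)$, where $\omega=(B_t)_{-\ell\le t\le0}$, and put
$G_u=\int f(y,\omega)e^{-\ii uy}dy$. With $\Delta=\bar X_\ell-X_{-m}$,
the variable $\E_{-m}F$ is $\E[f(y+\Delta,\omega)\mid\cP_m]$ evaluated at
$y=X_{-m}$. Plancherel's theorem in $y$ yields
\begin{equation}\label{eq:plancherel}
 \|\E_{-m}F\|^2=\frac1{2\pi}\int_\R
 \bigl|\E[G_ue^{\ii u\Delta}\mid\cP_m]\bigr|_2^2\,du.
\end{equation}
The function $\E G_u=\mu(Fe^{-\ii u\bar X_\ell})$ vanishes to order $k$
at zero. Taylor's formula and \eqref{eq:weighted} give
$|\E G_u|\le C|u|^k\ell^{kH}\|F\|_*$ and $|G_u|_2\le C\|F\|_*$.
Lemma~\ref{lem:decoupling} and integration in $u$ now give
\[
 \|\E_{-m}F\|\le Cm^{-H/2}\{(\ell/m)^{kH}+(\ell/m)^{1-H}\}\|F\|_* .
 \qedhere
\]
\end{proof}

The exponent $1-H/2$ exceeds $1/2$ for every $H<1$. This is why a single
strip has no transition at $H=3/4$.

Let $p_v$ be the $N(0,v)$ density. The coefficients of a symbol will be
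cancelled by the $1$-local functionals
\[
 \Lambda_j=L_1^{(j)}\circ\theta_{-1}\quad(0\le j<q),\qquad
 \Lambda_q=(-1)^q\int_{-1}^0p_1^{(q)}(X_s)\,ds.
\]

\begin{lemma}\label{lem:local-time}
All the norms $\|\Lambda_j\|_*$ are finite. On every window $[-\ell,0]$,
\[
 \widehat\Lambda_j(u)=(\ii u)^j\quad(j<q),\qquad
 \widehat\Lambda_q(u)=(\ii u)^qe^{-u^2/2}.
\]
For $j<q$, the variable $\sup_{0\le t\le1}|L_t^{(j)}|$ lies in
$L^2(\mu)$, and it is bounded in $L^2(\PP_x)$ uniformly in $x$.
\end{lemma}
\begin{proof}
For $j<q$, the occupation formula gives
\[
 \int_\R\Lambda_je^{\ii ux}dx=(\ii u)^j\int_{-1}^0e^{-\ii uB_s}ds.
\]
For $j=q$ the right side has the extra factor $e^{-u^2/2}$. The symbols
follow from \eqref{eq:centre} and scaling. For $s,t\in[-1,0]$ and each
integer $k\ge0$, Gaussian integration by parts gives
$|\E[B_s^kB_t^ke^{\ii u(B_t-B_s)}]|\le C_ke^{-u^2|t-s|^{2H}/4}$. So every
$u$-derivative of the displayed transform has second moment
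$O((1+|u|)^{2j-1/H})$. This is integrable for $j<q$, and for $j=q$ there
is additional Gaussian decay. By Plancherel's theorem,
$\|\Lambda_j\|_*<\infty$.

By \eqref{eq:symmetries} and \eqref{eq:local-scaling},
$\|L_t^{(j)}-L_s^{(j)}\|^2=C|t-s|^{2-(2j+1)H}$. The exponent exceeds one,
so dyadic chaining bounds the supremum in $L^2(\mu)$. Scaling and
Lemma~\ref{lem:density} then bound the oscillation of $L^{(j)}$ on
$[s,2s]$ by $Cs^{1-(j+1)H}$ in $L^2(\PP_x)$. Sum over $s=2^{-k}$.
\end{proof}

We now turn to $\nu$. For an $\ell$-local $F\in L^2(\nu)$, the average
$F^\circ=\int_0^1F(X+y)\,dy$ depends only on increments. Write
$\iota(t)=t$, and let $\eta_\ell$ be the analogue of $\eta$ on
$[-\ell,0]$, so that $|\eta_\ell|_2=\ell^{1-H}|\eta|_2$. By the
Cameron--Martin formula,
\begin{equation}\label{eq:kappa}
 \kappa(F):=\frac12\frac{d^2}{dz^2}\Big|_{z=0}\E F^\circ(B+z\iota)
 =\frac12\E\bigl[F^\circ\cdot(\eta_\ell^2-\E\eta_\ell^2)\bigr],
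 \qquad |\kappa(F)|\le C\ell^2\|F\|.
\end{equation}
Call $F$ \emph{even} if it is invariant under $(x,W)\mapsto(-x,-W)$.

\begin{lemma}\label{lem:periodic}
Let $F\in L^2(\nu)$ be $\ell$-local with $\nu(F)=0$. Then
$\|\E_{-m}F\|\le C(\ell/m)^\alpha\|F\|$ for all $m\ge1$, with
$\alpha=1-H$. If $F$ is even, one may take $\alpha=2-2H$. If moreover
$\kappa(F)=0$ and $H\ge1/2$, one may take $\alpha=4-4H$.
\end{lemma}
\begin{proof}
Assume $m\ge2\ell$. Fourier series replace \eqref{eq:plancherel} by a sum
over $u\in2\pi\Z$. Lemma~\ref{lem:decoupling}, applied to the nonzero
frequencies, gives $\|\E_{-m}(F-F^\circ)\|\le Ce^{-cm^{2H}}\|F\|$. It
remains to treat $F^\circ$, and by scaling we may take $\ell=1$.
Conditioning multiplies the norm of its $k$th chaos component by at most
$\min\{1,Cm^{H-1}\}^k$. If $F$ is even, the odd components vanish. This
proves the first two claims.

If $\kappa(F)=0$, the kernel $f_2$ of the second component is orthogonal
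to $\eta\otimes\eta$. By \eqref{eq:angle}, $T=T_1+T_2$, where
$T_1=\langle\cdot,\eta\rangle Y$ for some $Y\in\cP_m$, and the norms of
$T_1,T_2$ are $O(m^{H-1})$ and $O(m^{H-2})$. Since
$T_1^{\otimes2}f_2=0$, the second component contributes at most
$Cm^{2H-3}\|F\|$. Finally, $2H-3\le4H-4$ when $H\ge1/2$.
\end{proof}

\subsection{Crossing counts as sums of local functionals}
Let $\Phi_\ell$ be the number of crossings $[r,r']$ of the strip $[0,1]$
by $X$ with $r\in[-\ell,1-\ell)$ and $r'\in(-1,0]$. Put
\[
 \Phi_\ell^{\rm gr}(X)=\sum_{a\in\Z}\Phi_\ell(X-a),\qquad
 \Phi_\ell^\circ(X)=\int_\R\Phi_\ell(X-a)\,da=(\Phi_\ell^{\rm gr})^\circ.
\]
All three are $\ell$-local, and the last two are periodic and even. Let
$\Theta$ be the $(H/2)$-H\"older seminorm of $B$ on $[-1,0]$, raised to
the power $2/H$. It does not depend on $x$ and has all moments. Hence
\begin{equation}\label{eq:theta}
 m^{-\delta}\max_{1\le k\le m}\Theta\circ\theta_k\longrightarrow0
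 \quad\text{in probability, for every }\delta>0.
\end{equation}

\begin{lemma}\label{lem:crossings}
We have $\sum_\ell\Phi_\ell^{\rm gr}\le1+\Theta$ and
\[
 \|\Phi_\ell\|_*+\|\Phi^{\rm gr}_\ell\|_{L^2(\nu)}
 +\sup_{|z|\le1}|\Phi_\ell^\circ(B+z\iota)|_2\le Ce^{-c\ell}.
\]
Moreover,
$\sum_\ell b_0(\Phi_\ell)=\sum_\ell\nu(\Phi_\ell^{\rm gr})
=\sum_\ell\E\Phi_\ell^\circ=c_H$ and $\sum_\ell b_1(\Phi_\ell)=c_H/2$.
\end{lemma}
\begin{proof}
Crossings of the cells of a unit grid have disjoint interiors. Those
inside $[-1,0]$ have length at least $1/\Theta$, and at most one contains
the time $-1$ in its interior. This proves the first claim.

If $\Phi_\ell^{\rm gr}\ne0$, then $|B_{k+1}-B_k|\le1$ for all integers
$1-\ell\le k\le-2$. Given the past of $W$, each of these increments is
Gaussian with a fixed positive variance. The event thus has probability
at most $Ce^{-c\ell}$, also after a drift is added. In addition,
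$\Phi_\ell\ne0$ forces $|x|\le1+\sup_{[-1,0]}|B|$. The Cauchy--Schwarz
inequality gives the norm bounds.

The three means agree by Fubini's theorem, and \eqref{eq:indicatrix}
identifies their sum over $\ell$ with $c_H$. The reflection
$X\mapsto1-X$ preserves $\mu$ and $\Phi_\ell$, and it sends $\bar X_\ell$
to $1-\bar X_\ell$. So
$b_1(\Phi_\ell)=\mu(\Phi_\ell\bar X_\ell)=\mu(\Phi_\ell)/2$.
\end{proof}

\section{Martingale approximation}\label{sec:martingale}
Write $S_mF=\sum_{k=1}^mF\circ\theta_k$ and
$S_m^*F=\max_{k\le m}|S_kF|$. We say that an $\cF_0$-measurable
$F\in L^2(\mm)$ has \emph{decay exponent} $\alpha$ if
$\|\E_{-m}F\|=O(m^{-\alpha})$.

Self-similarity gives
\begin{equation}\label{eq:range}
 \mu\Bigl(\min_{[0,m]}|X|\le K\Bigr)\le2K+Cm^H.
\end{equation}
It follows that
\begin{equation}\label{eq:max}
 \Bigl\|\max_{1\le k\le m}|G\circ\theta_k|\Bigr\|=o(\sqrt m)
 \qquad\text{for every }G\in L^2(\mm).
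\end{equation}
Indeed, the left side is at most $\sqrt m\|G\|$, so it is enough to check
a dense class. Take $G$ bounded and, under $\mu$, supported in
$\{|X_0|\le K\}$. The left side is then $O(m^{H/2})$.

\begin{lemma}\label{lem:martingale}
Let $F$ have decay exponent $\alpha>0$. If $\alpha<1/2$, then
$\|S_m^*F\|=O(m^{1-\alpha})$. If $\alpha>1/2$, then
$\|S_m^*F\|=O(\sqrt m)$, and there is an $\cF_0$-measurable
$D\in L^2(\mm)$ with
\[
 \E_{-1}D=0,\qquad \|S_m^*(F-D)\|=o(\sqrt m).
\]
If $F$ is even, so is $D$.
\end{lemma}
\begin{proof}
We follow \cite{Gordin,Hannan}. The variables
$F_{(i)}=\E_{-i}F-\E_{-i-1}F$, $i\ge0$, are orthogonal. Thus
\[
 \sum_{m\le i<2m}\|F_{(i)}\|\le\sqrt m\,\|\E_{-m}F\|\le Cm^{1/2-\alpha}.
\]
Each sequence $(S_kF_{(i)})_k$ is a martingale. Doob's inequality, which
holds for $\sigma$-finite measures, gives
$\|S_m^*F_{(i)}\|\le2\sqrt m\|F_{(i)}\|$. For $\alpha<1/2$, apply this to
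$F=\sum_{i<m}F_{(i)}+\E_{-m}F$, and bound the contribution of the last
term by $m\|\E_{-m}F\|$.

For $\alpha>1/2$ we have $\sum_i\|F_{(i)}\|<\infty$, which gives the
bound $O(\sqrt m)$. Put $D=\sum_iF_{(i)}\circ\theta_i$. For fixed $i$,
the sum $S_k(F_{(i)}-F_{(i)}\circ\theta_i)$ telescopes to at most $2i$
terms. By \eqref{eq:max}, its maximum over $k\le m$ has norm
$o(\sqrt m)$. This norm is also at most $4\sqrt m\|F_{(i)}\|$, so
dominated convergence in $i$ applies. The construction commutes with the
reflection $(x,W)\mapsto(-x,-W)$.
\end{proof}

The quadratic variation of the approximating martingale is identified by
the following strong form of a Darling--Kac theorem.

\begin{lemma}\label{lem:ergodic}
For $G\in L^1(\mu)$, $\|S_mG-\mu(G)L_m\|_1=o(m)$. For $G\in L^1(\nu)$,
$\|S_mG-\nu(G)m\|_1=o(m)$.
\end{lemma}
\begin{proof}
Both left sides are at most $2m\|G\|_1$, and an integer shift of $G$
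changes them by $O(1)$. By density we may therefore assume that $G$ is
bounded and local and, under $\mu$, supported in $\{|X_0|\le K\}$. Under
$\nu$, apply Lemmas~\ref{lem:periodic} and~\ref{lem:martingale}.

Under $\mu$, the functional $F=G-\mu(G)\Lambda_0$ has $b_0(F)=0$. By
Lemma~\ref{lem:decay} it has a decay exponent $\alpha\in(H/2,1/2)$, so
$\|S_mF\|=O(m^{1-\alpha})$. By \eqref{eq:range}, $S_mF$ vanishes outside
a set of measure $O(m^H)$. Hence
$\|S_mF\|_1=O(m^{1-\alpha+H/2})=o(m)$.
\end{proof}

We use the following stable limit theorem; see \cite{Rootzen},
Theorem~1.2, and \cite{Jacod97}, Theorem~2.1. Let a filtration be
generated by a Brownian motion $W$ and an independent initial
$\sigma$-field. Let $\psi^n$ be predictable and square integrable on
bounded intervals, and let $\mathcal C$ be a continuous process. If, in
probability for every $t$,
\begin{equation}\label{eq:stable-criterion}
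 \int_0^t(\psi_r^n)^2dr\to\mathcal C_t,\qquad\int_0^t\psi^n_r\,dr\to0,
\end{equation}
then $\int_0^t\psi^n\,dW\st\beta_{\mathcal C_t}$.

Put $\QQ=\int\PP_x\,p_1(x)\,dx$. This probability is equivalent to $\mu$,
and $\QQ\le\mu$.

\begin{lemma}\label{lem:clt}
Let $F$ have a decay exponent greater than $1/2$, and put
$\sigma=\lim_m m^{-1/2}\|S_mF\|$.
\begin{enumerate}
\item[(a)] If $\mm=\mu$, then
$n^{(H-1)/2}(S_{\lfloor nt\rfloor}F)\circ\Sigma_n\st\sigma\beta_{L_t}$
under $\QQ$.
\item[(b)] If $\mm=\nu$ and $F$ is even, then
$(n^{-1/2}S_{\lfloor nt\rfloor}F,\,n^{-H}B_{nt})_{t\ge0}$ converges in
law under $\nu$ to $(\sigma\beta,B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $D$ from Lemma~\ref{lem:martingale}, so that $\sigma=\|D\|$. By
martingale representation, $D\circ\theta_1=\int_0^1d_r\,dW_r$ with
$\mm(\int_0^1d_r^2\,dr)=\sigma^2$. Set $d_{k+r}=d_r\circ\theta_k$ and
$M_t=\int_0^td_r\,dW_r$. Then $M_k=S_kD$. Lemma~\ref{lem:martingale} and
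\eqref{eq:max} give
$\|\sup_{t\le m}|S_{\lfloor t\rfloor}F-M_t|\|=o(\sqrt m)$. In view of
\eqref{eq:symmetries}, it is enough to treat $M$.

(a) We have $n^{(H-1)/2}M_{nt}\circ\Sigma_n=\int_0^t\psi^n\,dW$ with
$\psi_r^n=n^{H/2}d_{nr}\circ\Sigma_n$. Lemma~\ref{lem:ergodic},
\eqref{eq:symmetries} and \eqref{eq:local-scaling} give
\[
 \int_0^t(\psi^n_r)^2dr
 =n^{H-1}\Bigl(\int_0^{nt}d_r^2\,dr\Bigr)\circ\Sigma_n
 \longrightarrow\sigma^2L_t\quad\text{in }L^1(\mu).
\]
Next write $(\int_0^1|d_r|\,dr)\circ\theta_{-1}=G'+G''$, with
$G'\in L^1(\mu)$ and $\|G''\|\le\delta$. Then
\[
 \int_0^t|\psi_r^n|\,dr\le
 n^{H/2-1}(S_{\lceil nt\rceil}G'+S_{\lceil nt\rceil}G'')\circ\Sigma_n .
\]
The first term is $O(n^{-H/2})$ in $L^1(\mu)$. The second has norm at
most $(t+1)\delta$ in $L^2(\mu)$. Since $\delta>0$ is arbitrary,
\eqref{eq:stable-criterion} holds under $\QQ$.

(b) Take $\psi_r^n=d_{nr}(x,\sqrt n\,W_{\cdot/n})$; this substitution
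preserves $\nu$. Since $D$ is even,
$\nu(\int_0^1d_r\,dr)=\nu(W_1\cdot D\circ\theta_1)=0$. So
Lemma~\ref{lem:ergodic} gives \eqref{eq:stable-criterion} with
$\mathcal C_t=\sigma^2t$. Stable convergence implies joint convergence
with $B$, and undoing the substitution proves the claim.
\end{proof}

\section{One level: Brownian motion run at the local time}\label{sec:level}
\subsection{A theorem for measurable path functionals}
For $\ell\ge1$, let $F_\ell$ be a real $\ell$-local functional, and
assume that
\begin{equation}\label{eq:admissible}
 \sum_{\ell\ge1}\ell^2\|F_\ell\|_*<\infty.
\end{equation}
Put $b_j=\sum_\ell b_j(F_\ell)$. For integers $0\le m\le k$ define
\[
 A_{m,k}=\sum_{m\le i<i'\le k}F_{i'-i}\circ\theta_{i'},\qquad
 \widetilde A_{m,k}=A_{m,k}-\sum_{j<q}b_j(L_k^{(j)}-L_m^{(j)}),
\]
and set both to zero for $k<m$. They depend only on the path on $[m,k]$.

\begin{theorem}\label{thm:general}
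Assume \eqref{eq:admissible}, and define $\lambda_n$ as in
Theorem~\ref{thm:strip}. Under every $\PP_x$,
\[
 \frac{n^{(1-H)/2}}{\lambda_n}
 \Bigl\{n^{H-1}A_{1,\lfloor nt\rfloor}\circ\Sigma_n
 -\sum_{j<q}b_jn^{-jH}L_t^{(j)}\Bigr\}\st\sigma\beta_{L_t}.
\]
In the logarithmic case $\sigma^2=\sqrt{2/\pi}\,(2q-1)!!\,b_q^2$.
Otherwise $\sigma=\lim_m m^{-1/2}\|\widetilde A_{0,m}\|$.
\end{theorem}

\subsection{The critical indices}
When $(2q+1)H=1$, the functional $\Lambda_q$ needs a separate argument.
For $q=1,2$ its limit law is found in \cite{JNNP,HLX}. We give a proof
for all $q$, together with a maximal bound.

\begin{lemma}\label{lem:critical}
Let $(2q+1)H=1$ and $\gamma^2=\sqrt{2/\pi}\,(2q-1)!!$. Then
$\|S_m^*\Lambda_q\|=O(\sqrt{m\log m})$, and under $\QQ$,
\[
 n^{(H-1)/2}(\log n)^{-1/2}(S_{\lfloor nt\rfloor}\Lambda_q)\circ\Sigma_n
 \st\gamma\beta_{L_t}.
\]
\end{lemma}
\begin{proof}
Put $\Gamma_t^n=\int_0^tp_{\varepsilon^2}^{(q)}(X_s)\,ds$, where
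$\varepsilon=n^{-H}$. Since $(q+1)H=(1+H)/2$,
\[
 n^{(H-1)/2}(S_k\Lambda_q)\circ\Sigma_n=(-1)^q\Gamma^n_{k/n}.
\]
It suffices to prove that
$(\log n)^{-1/2}\Gamma_t^n\st\gamma\beta_{L_t}$ and
$\|\sup_{t\le1}|\Gamma_t^n|\|=O(\sqrt{\log n})$.

Given $\cF_0$, the variable $X_s$ is Gaussian, with a mean that we denote
by $Y_s$ and with variance $v(s)=k_H^2s^{2H}/(2H)$. Define
\[
 U=\int_0^1p^{(q)}_{\varepsilon^2+v(s)}(Y_s)\,ds,\qquad
 \Psi_n=k_H\int_0^1s^{H-1/2}p^{(q+1)}_{\varepsilon^2+v(s)}(Y_s)\,ds.
\]
For $0\le s\le t+1$, apply It\^o's formula to the martingale
$r\mapsto\E_rp^{(q)}_{\varepsilon^2}(X_s)$ on $[(s-1)_+,s\wedge t]$.
Integrating in $s$ by the stochastic Fubini theorem gives
\[
 \Gamma_t^n=M_t^n+U-U\circ\theta_t
 +\int_0^tp^{(q)}_{\varepsilon^2+v(1)}(Y_1)\circ\theta_r\,dr,\qquad
 M_t^n=\int_0^t\Psi_n\circ\theta_r\,dW_r .
\]
The integrand of $U$ is bounded by $Cs^{-(1+H)/2}$, and its $L^2(\mu)$
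norm is at most $Cs^{-1/2}$. Therefore
\begin{equation}\label{eq:critical-rest}
 |\Gamma_t^n-M_t^n|\le C(1+t),\qquad\|\Gamma_t^n-M_t^n\|\le C(1+t).
\end{equation}

Put $G_s=k_Hs^{H+1/2}p_{v(s)}^{(q+1)}(Y_s)=s^{-H/2}G_1\circ\Sigma_{1/s}$.
Then $|G_s|\le Cs^{-H/2}$ and $\|G_s\|_1=Cs^{H/2}$. Let
$\Psi_n'=\int_{1/n}^1G_s\,ds/s$. The heat equation and the identity
$\|p_v^{(k)}\|_{L^2(\R)}=C_kv^{-(2k+1)/4}$ give
\[
 \|\Psi_n-\Psi_n'\|\le C\int_0^{1/n}(ns)^{H+1/2}\frac{ds}s
 +C\int_{1/n}^1(ns)^{-2H}\frac{ds}s\le C.
\]
For fixed $z\in(0,1)$, apply Lemma~\ref{lem:ergodic} to
$\int_{-1}^0(G_1G_z)\circ\theta_r\,dr$ and rescale. We obtain
\[
 \Bigl\|\int_0^t(G_sG_{zs})\circ\theta_r\,dr-\mu(G_1G_z)L_t\Bigr\|_1
 \longrightarrow0\qquad(s\to0).
\]
This norm is always at most $2t\|G_1G_z\|_1\le Ctz^{H/2}$. Since
\[
 (\Psi_n')^2=2\int_{1/n}^1\frac{dz}z\int_{1/(nz)}^1G_sG_{zs}\frac{ds}s,
\]
dominated convergence in $z$ yields
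\[
 \frac1{\log n}\int_0^t(\Psi_n')^2\circ\theta_r\,dr\to\gamma_0^2L_t
 \quad\text{in }L^1(\mu),\qquad
 \gamma_0^2=2\int_0^1\mu(G_1G_z)\frac{dz}z .
\]
By the Cauchy--Schwarz inequality, the same holds for $\Psi_n$. Also
$\|\Psi_n'\|_1+\|\Psi_n-\Psi_n'\|\le C$, so
$\int_0^t\Psi_n\circ\theta_r\,dr$ is bounded in $L^1(\QQ)$. Now
\eqref{eq:stable-criterion} and \eqref{eq:critical-rest} give the stable
limit with constant $\gamma_0$. To evaluate it, use
$\|M_1^n\|^2/\log n\to\gamma_0^2$, the second bound in
\eqref{eq:critical-rest}, and Plancherel's theorem:
\[
 \|\Gamma_1^n\|^2=\frac{(2q-1)!!}{\sqrt{2\pi}}\int_0^1\!\!\int_0^1
 (|t-s|^{2H}+2\varepsilon^2)^{-q-1/2}\,ds\,dt\sim\gamma^2\log n .
\]

Finally, $|p_v^{(q)}(y)|\le C|y|^{-q-1}$ uniformly in $v$. With
\eqref{eq:critical-rest}, this gives
\[
 \sup_{t\le1}|\Gamma_t^n|\le\sup_{t\le1}|M_t^n|
 +C\bigl(1+\min_{[0,1]}|X|\bigr)^{-q-1}.
\]
The last term lies in $L^2(\mu)$ by \eqref{eq:range}, and Doob's
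inequality bounds the first.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
\emph{The stationary model.}
Put $\widetilde F=\sum_\ell F_\ell-\sum_{j<q}b_j\Lambda_j$. By
Lemma~\ref{lem:local-time}, the coefficients $b_0,\dots,b_q$ of
$F_\ell-\sum_{j\le q}b_j(F_\ell)\Lambda_j$ vanish, and its weighted norm
is at most $C\ell\|F_\ell\|_*$. Apply Lemma~\ref{lem:decay} with $k=q+1$
and sum over $\ell$, using \eqref{eq:admissible}. It follows that
$\widetilde F-b_q\Lambda_q$ has a decay exponent greater than $1/2$. If
$(2q+1)H>1$, so does $\Lambda_q$, by the same lemma with $k=q$.

Thus Lemmas~\ref{lem:martingale} and~\ref{lem:clt} apply to
$\widetilde F$ whenever $\lambda_n=1$. In the logarithmic case they show
that $\widetilde F-b_q\Lambda_q$ is negligible, and we use
Lemma~\ref{lem:critical}. In both cases,
\begin{equation}\label{eq:stationary-limit}
 \|S_m^*\widetilde F\|\le C\lambda_{2m}\sqrt m,\qquad
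 \frac{n^{(H-1)/2}}{\lambda_n}
 (S_{\lfloor nt\rfloor}\widetilde F)\circ\Sigma_n
 \st\sigma\beta_{L_t}\quad\text{under }\QQ.
\end{equation}
The terms whose windows straddle time zero are bounded by
$J=\sum_\ell\sum_{k=1}^{\ell-1}|F_\ell|\circ\theta_k$, which lies in
$L^2(\mu)$. Hence
\begin{equation}\label{eq:boundary}
 |\widetilde A_{m,k}-(S_k\widetilde F-S_m\widetilde F)|
 \le J\circ\theta_m\qquad(k\ge m).
\end{equation}
This gives the stated formula for $\sigma$ when $\lambda_n=1$.

\emph{Times away from zero.}
For $\delta>0$ define
\[
 \mathcal Z_t^{n,\delta}=n^{(H-1)/2}\lambda_n^{-1}
 \widetilde A_{\lceil\delta n\rceil,\lfloor nt\rfloor}\circ\Sigma_n .
\]
By \eqref{eq:stationary-limit} and \eqref{eq:boundary}, this process
converges stably under $\QQ$ to $\sigma\beta_{L_t-L_{t\wedge\delta}}$.
Both $\mathcal Z^{n,\delta}$ and the conditional law of its limit depend
only on $(X_t)_{t\ge\delta}$. For $0<\delta'\le\delta$,
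Lemma~\ref{lem:density} shows that $\PP_x\ll\QQ$ on
$\sigma(X_t:t\ge\delta')$. The convergence therefore holds under $\PP_x$
against bounded test variables measurable with respect to this
$\sigma$-field. As $\delta'\downarrow0$, these variables are dense in
$L^1(\sigma(X_t:t\ge0),\PP_x)$. So the convergence is stable under
$\PP_x$.

\emph{The initial interval.}
For $1\le m\le m'\le2m$, the bound \eqref{eq:boundary} gives
\[
 \sup_k|\widetilde A_{m,k}-\widetilde A_{m',k}|
 \le(S_m^*\widetilde F)\circ\theta_m+J\circ\theta_m+J\circ\theta_{m'}.
\]
The left side depends only on $(X_t)_{t\ge m}$. Apply
Lemma~\ref{lem:density} and \eqref{eq:stationary-limit}, and sum over
dyadic blocks. We obtain
\[
 \sup_{y\in\R}\Bigl\|\sup_k|\widetilde A_{1,k}-\widetilde A_{m,k}|
 \Bigr\|_{L^2(\PP_y)}\le C\lambda_{2m}m^{(1-H)/2}.
\]
The map $\Sigma_n$ sends $\PP_x$ to $\PP_{n^Hx}$. So for $\delta<1/2$ and
large $n$, replacing $\lceil\delta n\rceil$ by $1$ changes
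$\mathcal Z^{n,\delta}$ by a process whose supremum has $L^2(\PP_x)$ norm
at most $C\delta^{(1-H)/2}$. Letting $n\to\infty$ and then
$\delta\downarrow0$ gives
\[
 n^{(H-1)/2}\lambda_n^{-1}\widetilde A_{1,\lfloor nt\rfloor}\circ\Sigma_n
 \st\sigma\beta_{L_t}\quad\text{under }\PP_x .
\]

It remains to replace $L^{(j)}_{\lfloor nt\rfloor}-L_1^{(j)}$ by
$L^{(j)}_{nt}$. Let $G=\sup_{t\le1}|L_t^{(j)}|$. By \eqref{eq:max} and
Lemmas~\ref{lem:density} and~\ref{lem:local-time}, the variable
$\max_{m\le k<2m}G\circ\theta_k$ has norm $o(m^{(1-H)/2})$ in
$L^2(\PP_y)$, and $G$ itself has bounded norm, both uniformly in $y$.
Summing over dyadic blocks shows that the replacement is negligible. The
scaling relation \eqref{eq:local-scaling} completes the proof.\qed

\section{The whole grid: Brownian and Rosenblatt limits}\label{sec:grid}
This section proves the convergence statements of
Theorem~\ref{thm:grid}. For $V^\varepsilon(\rho)$ take
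$F_\ell=\Phi_\ell^{\rm gr}$ and $K_t=\sum_{a\in\Z}N^1(X,a,[0,t])$. For
$\overline V{}^\varepsilon$ take $F_\ell=\Phi_\ell^\circ$ and
$K_t=\TV^1(X,[0,t])$. Put $F=\sum_\ell F_\ell$. Lemma~\ref{lem:crossings}
and \eqref{eq:indicatrix} give
\[
 |K_t-S_{\lfloor t\rfloor}F|\le2+\Theta\circ\theta_{\lceil t\rceil},
\]
which is negligible by \eqref{eq:theta}. By self-similarity,
$(nV_t^\varepsilon,B_t)_{t\ge0}$ has the law of
$(K_{nt},n^{-H}B_{nt})_{t\ge0}$ under $\PP_{-\rho/\varepsilon}$. We study
this pair first under $\nu$.

\subsection{The range \texorpdfstring{$0<H<3/4$}{0 < H < 3/4}}
Apply Lemma~\ref{lem:periodic} to $F_\ell-\nu(F_\ell)$ and sum over
$\ell$, using Lemma~\ref{lem:crossings}. The even functional $F-c_H$ has
decay exponent $2-2H>1/2$. By Lemma~\ref{lem:clt}(b), the pair
$(n^{-1/2}(K_{nt}-c_Hnt),\,n^{-H}B_{nt})$ converges in law to
$(\sigma'\beta,B)$, where
\begin{equation}\label{eq:grid-variance}
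 \sigma'=\lim_{m\to\infty}m^{-1/2}\|K_m-c_Hm\|_{L^2(\nu)}.
\end{equation}

\subsection{The range \texorpdfstring{$3/4\le H<1$}{3/4 <= H < 1}}
Put $Q=B_{-1}^2-1$, so that $\nu(Q)=0$ and $\kappa(Q)=1$. Define
$\kappa_H=\sum_\ell\kappa(\Phi_\ell^\circ)$. Apply the last part of
Lemma~\ref{lem:periodic} to $F_\ell-\nu(F_\ell)-\kappa(F_\ell)Q$. By
\eqref{eq:kappa} and Lemma~\ref{lem:crossings} we may sum over $\ell$, so
$F-c_H-\kappa_HQ$ has decay exponent $4-4H$. When $H>3/4$, decrease this
exponent to a number in $(2-2H,1/2)$. Lemma~\ref{lem:martingale} gives
\begin{equation}\label{eq:reduction}
 \|S_m^*(F-c_H-\kappa_HQ)\|=
 \begin{cases}O(\sqrt m),&H=3/4,\\ o(m^{2H-1}),&H>3/4.\end{cases}
\end{equation}
The problem is thus reduced to the centred quadratic variation $S_mQ$,
whose behaviour is classical.

For $H=3/4$, the pair
$((n\log n)^{-1/2}S_{\lfloor nt\rfloor}Q,\,n^{-H}B_{nt})$ converges in
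law to $(\frac34\beta,B)$. Here the Gaussian limit is due to Breuer and
Major \cite{BM}, joint convergence follows from \cite{PecTud}, and
tightness follows from the equivalence of moments in the second chaos.

For $H>3/4$ we need the convergence \eqref{eq:rosenblatt}; see
\cite{Taqqu,NNT}. We recall why it holds locally uniformly and for real
$n$. The covariance $\E[R_t^nR_t^{n'}]$ is twice the squared $L^2$ norm
of the function obtained by averaging $H(2H-1)|r-s|^{2H-2}$ over the grid
rectangles of size $1/n\times1/n'$ in $[0,t]^2$. The kernel is square
integrable, so this covariance has a limit as $n,n'\to\infty$, and
$R_t^n$ is Cauchy in $L^2$. Likewise
$\E(R_t^n-R_s^n)^2\le C|t-s|^{4H-2}$ at grid points. Since $4H-2>1$, the
convergence is locally uniform in probability.

\subsection{A fixed position of the grid}
We have obtained, under $\nu$, the joint limit laws for $H\le3/4$. For
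$H>3/4$ we have shown that
\[
 n^{1-2H}(K_{nt}-c_Hnt-\kappa_HS_{\lfloor nt\rfloor}Q)\longrightarrow0
\]
in probability, locally uniformly. Compose all these processes with
$\theta_m$, where $m=\lfloor n^{1/4}\rfloor$. By
Lemma~\ref{lem:crossings} and \eqref{eq:theta}, this changes $K_{nt}$ by
$o(\sqrt n)$ in probability, locally uniformly in $t$ and uniformly in
$x$. The same holds for $S_{\lfloor nt\rfloor}Q$, because $Q$ has all
moments. The change in $n^{-H}B_{nt}$ tends to zero by self-similarity
and continuity.

By Lemma~\ref{lem:density}, the laws of the shifted processes under
$\PP_x$ and $\nu$ differ by at most $Ce^{-cm^{2H}}$ in total variation.
All the limits therefore hold under $\PP_{x_n}$ for arbitrary $x_n$.
Taking $x_n=-\rho/\varepsilon$ proves the three convergence statements.

\section{Strict positivity: local perturbations}\label{sec:positive}
For $h\in C_c^\infty((0,1))$, write $h_k=h(\cdot-k)$.

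\subsection{The Gaussian variances}
The next lemma is a version of the Chapman--Robbins bound \cite{CR} with
many almost orthogonal perturbations.

\begin{lemma}\label{lem:variance}
Let $h\in C_c^\infty((0,1))$. Let $E$ be an event determined by
$(X_t)_{0\le t\le1}$, with $\mm(E)>0$; if $\mm=\mu$, assume that $X_0$ is
bounded on $E$. Put $E_k=\theta_k^{-1}E$. Suppose that functionals
$\mathcal A_m\in L^2(\mm)$ satisfy
\[
 \mathcal A_m(X+h_k)-\mathcal A_m(X)\ge\delta>0
 \quad\text{a.e.\ on }E_k,\qquad 0\le k<m.
\]
Then $\|\mathcal A_m\|\ge c\sqrt m$.
\end{lemma}
\begin{proof}
Put
$G_k=\mathbf1_{E_k}(X-h_k)\exp(\xi_{h_k}-|\xi_h|_2^2/2)-\mathbf1_{E_k}(X)$.
Then $G_k=G_0\circ\theta_k\in L^2(\mm)$. For $\mathcal A\in L^2(\mm)$,
the Cameron--Martin formula gives
\[
 \mm(\mathcal AG_k)
 =\mm\bigl(\{\mathcal A(X+h_k)-\mathcal A(X)\}\mathbf1_{E_k}\bigr).
\]
In particular $\mm(\mathcal A_m\sum_{k<m}G_k)\ge m\delta\,\mm(E)$.

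For $j\ne k$, the shift by $h_k$ leaves the path on $[j,j+1]$ unchanged
and adds $r_{jk}=\E[\xi_{h_j}\xi_{h_k}]$ to $\xi_{h_j}$. Two applications
of the Cameron--Martin formula yield
\[
 \mm(G_jG_k)=(e^{r_{jk}}-1)\,\mm(E_j\cap E_k).
\]
The decay of $g_h$ gives $|r_{jk}|\le C|j-k|^{-H-3/2}$. Hence
$\|\sum_{k<m}G_k\|^2\le Cm$, and the Cauchy--Schwarz inequality finishes
the proof.
\end{proof}

One perturbation serves for all three crossing functionals. Put
\[
 E=\Bigl\{\max_{0\le t\le1}\bigl|X_t-(\tfrac12-|2t-1|)\bigr|<0.1\Bigr\},
\]
understood modulo integer translations under $\nu$. It has positive
measure because $B$ has full support. Choose $h\ge0$ supported in
$[0.45,0.55]$, with $h(1/2)=1$. On $E$ we have $X>0.3$ on the support of
$h$. So adding $h$ changes neither the local time near level zero nor
its derivatives.

The number of crossings of $[a,a+1]$ is the largest number of
alternations between low times, where $X\le a$, and high times, where
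$X\ge a+1$. If $a<-0.4$, adding $h$ preserves all low times and all high
times, so no crossing is lost. If $a\ge-0.4$, the unperturbed window
contains no high time, and it begins and ends with low times. Again no
crossing is lost. If $|a|\le0.4$, the time $1/2$ becomes high, so at
least two crossings are gained.

The strip count and the grid count therefore increase by at least $2$.
By \eqref{eq:indicatrix}, the truncated variation increases by at least
$1.6$. Lemma~\ref{lem:variance} gives
\begin{equation}\label{eq:lower}
 \Bigl\|N^1(X,0,[0,m])-\sum_{j<q}b_jL_m^{(j)}\Bigr\|_{L^2(\mu)}
 \ge c\sqrt m,\qquad
 \|K_m-c_Hm\|_{L^2(\nu)}\ge c\sqrt m .
\end{equation}

\subsection{The Rosenblatt coefficient}
We use the comparison of Bednorz and \L ochowski \cite{BL26},
Corollary~3. If $Y,Y'$ are centred Gaussian processes with continuous
paths on $[0,m]$, and $\E(Y_t-Y_s)^2\le\E(Y_t'-Y_s')^2$ for all $s,t$,
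then
\begin{equation}\label{eq:comparison}
 \E\TV^1(Y,[0,m])\le\E\TV^1(Y',[0,m]).
\end{equation}

\begin{lemma}\label{lem:kappa}
The function $c(z)=\lim_m m^{-1}\E\TV^1(B+z\iota,[0,m])$ satisfies
$c''(0)=2\kappa_H>0$.
\end{lemma}
\begin{proof}
By \eqref{eq:indicatrix}, $c(z)=\sum_\ell\E\Phi_\ell^\circ(B+z\iota)$.
For $|z|\le1$, the Cameron--Martin formula and Lemma~\ref{lem:crossings}
bound the $k$th derivative of the $\ell$th term by
$C_k\ell^ke^{-c\ell}$. So the series can be differentiated termwise, and
$c''(0)=2\kappa_H$. The function $c(z)$ is even. Adding $z\iota$ changes
the truncated variation on $[0,m]$ by at most $m|z|$. Dominated
convergence and Taylor's formula give, as $\tau\downarrow0$,
\begin{equation}\label{eq:drift}
 \lim_{m\to\infty}\frac1m\E\TV^1(B+\tau Z\iota,[0,m])
 =\E c(\tau Z)=c_H+\kappa_H\tau^2+O(\tau^3).
\end{equation}

Choose a nonzero $h\in C_c^\infty((0,1))$ with $|h'|\le1$. Put
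$Y=\sum_{0\le k<m}Z_kh_k$, where the $Z_k$ are standard normal variables
independent of each other and of $B$. The variance of $Y_t-Y_s$ is
$(h_k(t)-h_k(s))^2$ if $s,t\in[k,k+1]$, and it is $h_k(t)^2+h_j(s)^2$ if
$t$ and $s$ lie in different unit intervals $[k,k+1]$ and $[j,j+1]$. In
both cases it is at most $(t-s)^2$. By \eqref{eq:comparison},
\begin{equation}\label{eq:bumps}
 \E\TV^1(B+\tau Y,[0,m])\le\E\TV^1(B+\tau Z\iota,[0,m]).
\end{equation}

We bound the left side from below by adding one term of $Y$ at a time.
Fix $k$ and write $B=B'+\vartheta h_k$, where
$\vartheta=\xi_{h_k}/|\xi_h|_2^2$. By \eqref{eq:CM}, $\vartheta$ is
independent of $B'$. Its variance is $v_0=|\xi_h|_2^{-2}$. The random
function
\[
 \phi(r)=\TV^1\Bigl(B'+\tau\sum_{j<k}Z_jh_j+rh_k,\,[0,m]\Bigr)
\]
is convex, Lipschitz, and independent of $(\vartheta,Z_k)$. By
\eqref{eq:indicatrix}, cutting a time interval at one point lowers
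$\TV^1$ by an amount in $[0,1]$. Hence
\[
 \phi(r)-\phi(0)\ge\TV^1(B'+rh_k,[k,k+1])-\TV^1(B',[k,k+1])-2.
\]
The right side tends to infinity with $|r|$, and its law as a function
of $r$ does not depend on $k,m,\tau$. So there is a fixed $r_0$ such
that, with probability at least $1/2$,
\[
 \int(r_0-|r|)_+\,\phi''(dr)=\phi(r_0)+\phi(-r_0)-2\phi(0)\ge1.
\]
Since $\phi''$ is a nonnegative measure, the heat equation gives, for
$\tau\le1$,
\[
 \E[\phi(\vartheta+\tau Z_k)-\phi(\vartheta)]
 =\frac12\E\int_0^{\tau^2}\!\!\int_\R p_{v_0+v}(r)\,\phi''(dr)\,dv
 \ge\delta\tau^2,
\]
where $\delta>0$ does not depend on $k,m,\tau$. Summing over $k$, we see
that the left side of \eqref{eq:bumps} is at least
$\E\TV^1(B,[0,m])+m\delta\tau^2$. Comparison with \eqref{eq:drift} gives
$\kappa_H\ge\delta$.
\end{proof}

\section{Completion and scope}
Theorem~\ref{thm:grid} follows from Section~\ref{sec:grid}. Its constants
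are positive by \eqref{eq:grid-variance}, \eqref{eq:lower} and
Lemma~\ref{lem:kappa}.

For Theorem~\ref{thm:strip}, apply Theorem~\ref{thm:general} with
$F_\ell=\Phi_\ell$ and $x=-a$. Lemma~\ref{lem:crossings} verifies
\eqref{eq:admissible} and gives $b_0$ and $b_1$. Here
$A_{m,k}=N^1(X,0,[m,k])$ and
$N_t^\varepsilon(a)=N^1(X,0,[0,nt])\circ\Sigma_n$. The crossings in
$[0,nt]$ that are not contained in $[1,\lfloor nt\rfloor]$ are negligible
by \eqref{eq:theta}. In the logarithmic case $\sigma>0$ by its formula,
and otherwise $\sigma>0$ by \eqref{eq:lower}.

For Corollary~\ref{cor:discrete}, take $F_1=f(X_{-1},X_0-X_{-1})$ and
$F_\ell=0$ for $\ell\ge2$. The variable
$\bar X-(X_{-1}+X_0)/2=\zeta-B_{-1}/2$ is independent of $B_{-1}$ and has
variance $w-1/4$. Therefore $\widehat F_1$ is the left side of
\eqref{eq:discrete-symbol}. For sign changes it equals
\[
 e^{u^2/8}\,\E\frac{2\sin(u|Z|/2)}u
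 =\sqrt{2/\pi}\,\Bigl(1+\frac{u^2}{24}+O(u^4)\Bigr),
\]
which gives the stated coefficients. Let $H>1/5$. To see that
$\sigma>0$, apply Lemma~\ref{lem:variance} to $-\widetilde A_{0,m}$, with
$h(1/2)=1$ and
\[
 E=\{-\tfrac34<X<-\tfrac14\text{ on }[0,1],\ L_1(X+h)\ge\delta\},
\]
where $L_1(X+h)$ is the local time of $X+h$ at zero. Adding $h$ leaves
the samples unchanged and raises the local time by at least $\delta$. If
$\max_{[0,1]}|B|<1/8$, then $B+h$ spends positive time in $(3/8,5/8)$.
The occupation formula thus gives $\mu(E)>0$ for small $\delta$. This
completes the proofs.

We do not obtain closed forms for $\sigma'$, $\kappa_H$, the
non-logarithmic variances $\sigma^2$, or the strip coefficients $b_j$
with $j\ge2$. In particular, at $H=1/5,1/7,\dots$ we do not decide
whether $b_q$ vanishes for the strip count. Theorem~\ref{thm:strip}
covers both alternatives, and the leading error term at these indices is
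the same in either case. Nonuniform Lebesgue partitions are not treated.

\end{document}
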